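\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage[fleqn]{amsmath}
\usepackage{amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bRc}{\check{\mathbf{R}}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bP}{\boldsymbol{\Phi}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\cchi}{\langle\chi|}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\Large\bf The open XYZ spin 1/2 chain: all correlation functions\\[3pt]
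in the half-infinite limit, for unconstrained boundary fields}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\begin{abstract}
We study the antiferromagnetic open XYZ spin 1/2 chain with boundary fields of arbitrary strength and direction. The two fields are not related by a constraint: we only ask that their components along the easy axis select the same N\'eel order. We prove that the ground state mean value of every local operator converges when the length tends to infinity, and we compute the limit. For an explicit basis of the $4^m$ operators on the first $m$ sites, each mean value is a single $m$-fold integral of theta functions. The proof uses no Bethe roots and no hypothesis on the infinite lattice. We derive functional equations from the finite chain, solve them by integrals, and show that the solution is unique.
\end{abstract}

\tableofcontents

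\section{Introduction}

This article is devoted to the zero temperature correlation functions of the half-infinite XYZ spin 1/2 chain with a magnetic field on its first site. We compute all of them in the antiferromagnetic regime, for any field with a non-zero component along the easy axis. We also prove that our formulas are the limits of the correlation functions of the finite chain.

For the XXZ chain with a longitudinal boundary field, multiple integral representations were obtained by vertex operators \cite{JKKKM} and by Bethe Ansatz \cite{KKMNST}. Some non-diagonal boundary conditions were reached in \cite{BK,NT22}. The XYZ chain is harder, because no component of the spin is conserved. Baxter's vertex-IRF transformation \cite{Bax73} replaces spins by heights, but an operator which changes the height is not local in the new variables: it carries the tail operator of Lashkevich and Pugai \cite{LP}. By combining this construction with the boundary states of \cite{MW}, Hara \cite{Hara} obtained integral formulas for the XYZ chain with a boundary. As always in the vertex operator approach, they rest on hypotheses about the infinite lattice which are not derived from the finite chain.

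Niccoli and Terras started instead from the finite chain. With correlation functions as their aim, they solved it by Separation of Variables and found Slavnov-type determinants for scalar products, when the six boundary parameters obey one constraint \cite{NT24}. Under this constraint they then represented a set of elementary blocks as multiple sums and, in the thermodynamic limit, as multiple integrals without tail operators \cite{NT25}. Three problems remained. One has to remove the constraint, and to reach all local operators. One also has to control the limit, which in a Bethe Ansatz approach requires the identification of the ground state roots and a proof of their condensation (see \cite{Koz} for the periodic XXZ chain). Theorem~\ref{th-main} solves these three problems for couplings $J_z>J_y>J_x>0$.

The proof has three steps. We first show that a fused monodromy matrix is exponentially small in operator norm. This identifies the ground state, and it shows that certain mean values satisfy, in the limit, a reduced form of the boundary quantum Knizhnik--Zamolodchikov equations of \cite{JKKMW}. The idea that the inversion relation becomes exact for long chains is an old one \cite{Bax82}, see also \cite{IMP}, and functional equations of this type were derived on finite lattices in \cite{AK}. We then solve the equations by integrals. The integrands are modelled on the weight functions of \cite{FTV}, and the reflections are handled by a change of variable, as in \cite{JKKMW,RSV}. The new feature is that each integration variable carries a vector of $\mathbb{C}^2$ which may be paired with an arbitrary covector. This takes the place of the tail operator. Finally, we prove uniqueness by Fredholm theory, starting from the Ising limit.

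The article is organised as follows. Section~\ref{sec-alg} presents the model and its algebraic structure. In section~\ref{sec-gs} we characterise the ground state. Our main result is stated in section~\ref{sec-main} and proved in section~\ref{sec-proof}. The normalisation functions and the Ising limit are treated in the appendix.

\section{The reflection algebra of the open XYZ chain}\label{sec-alg}

\subsection{The model}

Throughout, $\eta=i\zeta$ and $\pi\omega=i\varpi$, with $0<2\zeta<\varpi$. The Jacobi theta functions $\theta_j(u|\omega)$ have quasi-periods $\pi$ and $\pi\omega$. We write $\theta_j(u)=\theta_j(u|\omega)$, $[u]=\theta_1(u)$, and $(\theta_{(0)},\theta_{(x)},\theta_{(y)},\theta_{(z)})=(\theta_1,\theta_4,\theta_3,\theta_2)$. With the conventions of \cite{NT24}, the Hamiltonian is
\begin{equation}\label{H}
H=\sum_{\mu=x,y,z}\Big[\sum_{l=1}^{N-1}J_\mu\sigma_l^\mu\sigma_{l+1}^\mu+h_+^\mu\sigma_1^\mu+h_-^\mu\sigma_N^\mu\Big],
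\qquad J_\mu=\frac{\theta_{(\mu)}(\eta)}{\theta_{(\mu)}(0)},
\end{equation}
with real fields $h_\pm$. Up to a positive factor, these are all the couplings with $J_z>J_y>J_x>0$. By rotations of the spins, possibly on one sublattice only, they cover every chain with distinct $|J_\mu|$ and $J_xJ_yJ_z>0$.

Let $V=\mathbb{C}^2$ and $\chi=e_1\otimes e_2-e_2\otimes e_1$. We denote by $\cchi$ the linear form $u\otimes u'\mapsto u\wedge u'=u_1u_2'-u_2u_1'$, and by $u^\perp$ the form $u\wedge\cdot\,$. Let $P$ be the permutation of $V\otimes V$. The eight-vertex R-matrix is $R=P\check R$, where, with $\sigma^0=1$,
\begin{equation}\label{R}
\check R(u)\,(\sigma^\mu\otimes1)\chi=[u+\eta]\,\frac{\theta_{(\mu)}(\frac{\eta-u}2)}{\theta_{(\mu)}(\frac{\eta+u}2)}\,(\sigma^\mu\otimes 1)\chi,\qquad \mu=0,x,y,z.
\end{equation}
The solution of the reflection equation associated with a field $h$ is \cite{IK}
\begin{equation}\label{K}
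K(x)=\frac{[2x]}{2}\Big(\frac1{[x]}+\sum_{\mu=x,y,z}\frac{h^\mu\,\theta_{(\mu)}(0)}{[\eta]\,\theta_{(\mu)}(x)}\,\sigma^\mu\Big).
\end{equation}
Its adjugate matrix is $K(-x)$. We parametrise the field by
\begin{equation}\label{h}
h^\mu=\frac{e_\mu[\eta]}{\theta_{(\mu)}(0)}\prod_{i=1}^3\frac{\theta_{(\mu)}(\alpha_i)}{[\alpha_i]},\qquad e_x=e_z=1,\quad e_y=-i.
\end{equation}
Then $K(x)K(-x)=A(x)A(-x)$, with $A(x)=\prod_i[\alpha_i-x]/[\alpha_i]$. The values
\begin{equation}\label{alpha}
\alpha_1=i\beta_1,\quad \alpha_2=\tfrac{\pi\omega}2+\beta_2,\quad \alpha_3=\tfrac\pi2+i\beta_3,\qquad 0<\beta_1,\beta_3<\varpi,\quad \beta_2\in\mathbb{R},
\end{equation}
give exactly the real fields with $h^z<0$. Indeed, for such a field, $\det K$ is a cubic polynomial in the Weierstrass function $\wp(x)$, up to a fixed factor. Its roots interlace the three half-period values, and so correspond to points \eqref{alpha}. They determine the $(h^\mu)^2$, and the signs of $h^x$ and $h^y$ are changed by $\beta_2\mapsto-\beta_2$ and $\beta_2\mapsto\pi-\beta_2$. Fields with $h^z>0$ are obtained by conjugating $K$ with $\sigma^x$.

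We write $K_\pm$ for the matrices \eqref{K} of $h_\pm$. We always take $h_+^z<0$, and symbols without a subscript refer to $h_+$.

The vertex-IRF transformation involves the even vector $X(u)=(\theta_2(u|2\omega),\theta_3(u|2\omega))^t$. The coordinates of $X(u)\otimes X(u')$ in the basis of \eqref{R} are constant multiples of $\theta_{(\mu)}(\frac{u-u'}2)\,\theta_{(\mu)}(\frac{u+u'}2)$, and in particular
\begin{equation}\label{wedge}
X(u)\wedge X(u')=\big[\tfrac{u'-u}2\big]\big[\tfrac{u'+u}2\big].
\end{equation}
Hence \eqref{R} gives Baxter's pair propagation relation \cite{Bax73}: for all $\lambda$,
\begin{equation}\label{pair}
\check R(y-y')\,X(\lambda+\eta+y)\otimes X(\lambda+y')=[y-y'+\eta]\,X(\lambda+\eta+y')\otimes X(\lambda+y).
\end{equation}
Its boundary counterpart (see \cite{FHSY}) is
\begin{equation}\label{KX}
K(x)X(a+x)=A(x)X(a-x),\qquad a=-\alpha_1-\alpha_2-\alpha_3 .
\end{equation}
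To check it, take the exterior product of the difference of the two sides with $X(z+x)$. This is a theta function of order four in $x$, which vanishes at the four half-periods, and the sum of whose zeros depends on $z$. So it is zero. Since $K$ is invariant when two of the $\alpha_i$ change sign, \eqref{KX} also holds after such a change. The change $(\alpha_1,\alpha_3)\mapsto(-\alpha_1,-\alpha_3)$ sends $a$ to $-b$, where
\begin{equation}
b=-\alpha_1+\alpha_2-\alpha_3 .
\end{equation}

\subsection{Normalised matrices and rows}

Let $S$ be the strip $-\zeta\le\im u\le0$, and $S_\delta$ its $\delta$-neighbourhood. In the appendix we construct a $\pi$-periodic function $\kappa$ and a $\pi$-antiperiodic function $k$ such that
\begin{align}
&\kappa(0)=[\eta],&&\kappa(u)\kappa(-u)=[\eta+u][\eta-u],&&\kappa(-\eta-u)=\kappa(u),\label{kappa}\\
&k(0)=1,&&k(x)k(-x)=A(x)A(-x),&&k(-\eta-x)\,\kappa(2x)=[2x+2\eta]\,k(x).\label{k}
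\end{align}
They are holomorphic and have no zeros, $\kappa$ for $-2\zeta<\im u<\zeta$ and $k$ near $S$. We set $\bR=R/\kappa$, $\bRc=P\bR$, $\bK_\pm=K_\pm/k_\pm$ and $\widehat\bK(x)=K(x)/k(-x)$. The only poles of $\bR$ near the strip $|\im u|\le\zeta$ are at $\eta+\pi\Z$. We have $\bK(x)\bK(-x)=1$, $\tr\bK(-\eta)=1$, and
\begin{equation}\label{Rprop}
\bR(0)=P,\quad \bR(u)\bR(-u)=1,\quad \bR(u)^\dagger=\bR(-\bar u),\quad \sigma_1^y\bR^{t_1}(u)\sigma_1^y=-\bR(-\eta-u).
\end{equation}
It follows that
\begin{equation}\label{singlet}
\bR_{13}(u)\bR_{23}(u-\eta)\,\chi_{12}=-\chi_{12},\qquad \cchi_{12}\,\bR_{13}(u-\eta)\bR_{23}(u)=-\cchi_{12}.
\end{equation}
By \eqref{R}, $\check R(2x+\eta)(K(x)\otimes1)\chi=-[2x](K(-\eta-x)\otimes1)\chi$. Therefore
\begin{equation}\label{kvec}
\bk(x)=(\bK_-(-\eta-x)\otimes1)\chi\qquad\text{satisfies}\qquad \bRc(-\eta-2x)\,\bk(x)=\bk(-\eta-x).
\end{equation}

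A \emph{row} is a list $y=(y_1,\dots,y_n)$ of complex numbers, which label the factors of $V^{\otimes n}$. We consider three kinds of \emph{moves} on rows, each with a matrix:
\begin{equation}\label{moves}
\begin{aligned}
&\text{exchange } y_l\leftrightarrow y_{l+1}:&&\bRc_{l,l+1}(y_l-y_{l+1}),\\
&\text{right reflection } y_n\mapsto-y_n:&&\bK(y_n)_n,\\
&\text{left reflection } y_1\mapsto-2\eta-y_1:&&\widehat\bK(y_1+\eta)_1.
\end{aligned}
\end{equation}
By the Yang--Baxter, reflection and unitarity relations, the product of the matrices along a sequence of moves depends only on the initial and final rows, when the entries are generic. Equation \eqref{singlet} gives the following \emph{passing rule}. Moving an entry across two adjacent entries $(u,u-\eta)$ preserves the vector $\chi$ on this pair, up to a factor $-1$. The same holds for the form $\cchi$ on two adjacent entries $(u-\eta,u)$.

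\subsection{The transfer matrix}

For real inhomogeneity parameters $\xi_1,\dots,\xi_N$, let $\bP_0(u)=\bR_{01}(u-\xi_1)\cdots\bR_{0N}(u-\xi_N)$. In products of such matrices, the subscripts of $\bP$ refer to different auxiliary copies of $V$. We define
\begin{equation}\label{UT}
\bU(x)=(-1)^N\,\bP_1(-\eta-x)\,\bP_2(x)\,\bk(x),\qquad \bT(x)=\cchi\,(1\otimes\bK(x))\,\bU(x).
\end{equation}
Thus $\bU$ is a vector of $V\otimes V$ whose components are operators on the chain. By crossing symmetry, $\bT(x)$ is a scalar multiple of Sklyanin's transfer matrix \cite{Skl}, denoted by $\mathcal{T}(x+\eta/2)$ in \cite{NT24}. The $\bT(x)$ commute, and
\begin{equation}\label{Tprop}
\bT(x+\pi)=\bT(-\eta-x)=\bT(x),\qquad \bT(x)^\dagger=\bT(-\bar x),\qquad \bT(0)=1.
\end{equation}
For $\xi=0$ we have
\begin{equation}\label{Hder}
H=E_N+\frac{[\eta]}{\theta_1'(0)}\,\bT'(0),
\end{equation}
where $E_N$ is a constant. We shall only allow $\xi_1,\dots,\xi_m$ to be non-zero, with $m$ fixed. The right-hand side of \eqref{Hder} then defines a self-adjoint operator $H_\xi$. The usual computation of $\bT'(0)$ shows that $H_\xi-H$ acts on the first $m+1$ sites, does not depend on $N$ for $N>m+1$, and tends to zero with $\xi$.

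Now take $m$ pairs $(-\eta-x_j,x_j)$. An exchange matrix passes through a product $\bP_1(y_1)\cdots\bP_n(y_n)$ and exchanges the two arguments. Moreover, $\bk(x_1)\otimes\dots\otimes\bk(x_m)$ is sent to the vector of the same form if one exchanges the two entries of a pair, by \eqref{kvec}, or two adjacent pairs, by the reflection equation for $K_-$. Hence, for every ordering $y$ of these $n=2m$ numbers, there is an operator-valued vector $\G[y]$ with three properties:
\begin{itemize}
\item exchanges act on $\G[y]$ by their matrices;
\item $\G[y]$ is the ordered product of the $\bU$'s when the two entries of each pair are adjacent;
\item $\G[y]$ is $\bP_1(y_1)\cdots\bP_n(y_n)$ applied to a numerical vector which, up to a sign, does not depend on $N$.
\end{itemize}
We write $\G(x)$ for the vector associated with the \emph{nested row}
\begin{equation}\label{nested}
y(x)=(-\eta-x_1,\dots,-\eta-x_m,\,x_m,\dots,x_1).
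\end{equation}
On $x=(x_1,\dots,x_m)$ we define $s_0:x_1\mapsto-x_1$, $s_j:x_j\leftrightarrow x_{j+1}$ for $0<j<m$, and $s_m:x_m\mapsto-\eta-x_m$. The matrices which take $y(x)$ to $y(s_jx)$ are
\begin{equation}\label{M}
\begin{aligned}
&M_0(x)=\widehat\bK(-x_1)_1\,\bK(x_1)_n,\qquad M_m(x)=\bRc_{m,m+1}(-\eta-2x_m),\\
&M_j(x)=\bRc_{j,j+1}(x_{j+1}-x_j)\,\bRc_{n-j,n-j+1}(x_{j+1}-x_j)\qquad(0<j<m).
\end{aligned}
\end{equation}
By construction, $\G(s_jx)=M_j(x)\G(x)$ for $j\ge1$.

\section{The ground state}\label{sec-gs}

From now on the parameters stay in a compact set, on which $h_\pm^z\neq0$. The constants $C,c,\delta>0$ do not depend on $N$. A quantity is \emph{negligible} if its norm is $O(\varrho^N)$ for some $\varrho<1$. As $\delta$ can be decreased, a negligible quantity remains so after multiplication by a fixed number of factors $e^{C\delta N}$.

\subsection{The inversion relation}

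\begin{lemma}\label{lem-fused}
The entries of $\bP(u)$ have norm at most $1$ on $S$, and at most $e^{C\delta N}$ on $S_\delta$. The operator $\Psi(x)=\frac12(1+P)\,\bP_1(x)\bP_2(x-\eta)$ is negligible for $|\im x|\le\zeta/4$.
\end{lemma}

\begin{proof}
For real $u$, $\bP(u)$ is unitary. By \eqref{Rprop}, taking the adjoint of each entry of $\bP(u)$ gives $(-1)^N\sigma^y\bP(\bar u-\eta)\sigma^y$. So the entries have norm at most $1$ on both edges of $S$, hence on $S$. The bound on $S_\delta$ follows from $\|\bR(u)\|\le e^{C|\im u|}$ near the real axis.

We have $\bP_1(x)\bP_2(x-\eta)=\prod_lL_l(x-\xi_l)$, with $L_l(x)=\bR_{1l}(x)\bR_{2l}(x-\eta)$. Each $L_l$ preserves the line $\mathbb{C}\chi$, and $(1+P)L_l(0)=0$. Hence $\Psi$ vanishes at the points $\xi_l+\pi\Z$, counted with multiplicity.

By \eqref{R}, $W=\check R(\eta)/[2\eta]$ has kernel $\mathbb{C}\chi$, and its other eigenvalues are the positive numbers $1/J_\mu$. For $x=t+\eta/2$ with $t$ real, the Yang--Baxter equation reads $WL_l(x)=\bR_{1l}(t-\frac\eta2)\bR_{2l}(t+\frac\eta2)W$. With \eqref{Rprop} it gives $L_l^\dagger WL_l=W$. Therefore $\|\Psi\|\le(J_z/J_x)^{1/2}$ on the line $\im x=\zeta/2$. The adjoints of the entries of $\Psi(x)$ are, up to signs and order, the entries of $\Psi(\bar x)$. So the same bound holds on $\im x=-\zeta/2$, up to an absolute constant.

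We now divide $\Psi$ by $\prod_l\tanh\frac{\pi(x-\xi_l-n_l\pi)}{2\zeta}$, which has modulus one on both lines, and apply the maximum principle. At a given $x$ we may choose the integers $n_l$ such that $|\operatorname{Re}x-\xi_l-n_l\pi|\le\pi/2$. This proves the claim.
\end{proof}

For $\xi=0$ we may divide by $\sin^Nx$ instead, which gives, with an absolute constant $C$,
\begin{equation}\label{sinbound}
\|\Psi(x)\|\le C\,(J_z/J_x)^{1/2}\sinh^{-N}(\zeta/2),\qquad x\in\mathbb{R}.
\end{equation}

\begin{lemma}\label{lem-Y}
Let $|\im x_1|\le\delta$ and $x_2,\dots,x_m\in S_\delta$. There is an operator-valued vector $Y$ such that, up to negligible terms,
\begin{equation}\label{Y}
\G(x)\,\bT(-x_1)=\bK(-x_1)_n\,Y,\qquad \bT(x_1)\,\G(s_0x)=\widehat\bK(-x_1)_1\,Y.
\end{equation}
This holds locally uniformly outside the hyperplanes $x_i\pm x_j\in\pi\Z+\eta\Z$, $i\ne j$. Moreover,
\begin{equation}\label{inv}
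\bT(x)\bT(-x)=1+\text{negligible},\qquad |\im x|\le\delta.
\end{equation}
\end{lemma}

\begin{proof}
Add the pair with parameter $-x_1$. Put $(u_1,u_2,u_3,u_4)=(-\eta-x_1,\,x_1,\,x_1-\eta,\,-x_1)$, and let $y'$ be the nested row of $x_2,\dots,x_m$. Then
\[
\G[u_1,y',u_2,u_3,u_4]=\G(x)\,\bU(-x_1),\qquad \G[u_1,u_2,u_3,y',u_4]=\bU(x_1)\,\G(s_0x).
\]
By Lemma~\ref{lem-fused}, the part of the first vector which is symmetric in the factors of $u_2,u_3$ is negligible. So this vector is $-\chi_{u_2u_3}\otimes Y$ for some $Y$, up to a negligible term. The second vector is obtained by moving the pair $(u_2,u_3)$ across $2m-2$ entries. By the passing rule it has the same form, with the same $Y$.

Apply $\cchi(1\otimes\bK(-x_1))$ to the factors of $u_3,u_4$ in the first vector. Apply $\cchi(1\otimes\bK(x_1))=\cchi(\widehat\bK(-x_1)\otimes1)$ to the factors of $u_1,u_2$ in the second. The contraction of $\cchi$ with $\chi$ along one factor is minus the identity, and we obtain \eqref{Y}.

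For $m=1$, \eqref{Y} shows that $\bT(x)\bT(-x)-\cchi Y$ is negligible. In the order $(u_2,u_1,u_4,u_3)$, \eqref{singlet} and $\bK_-(x)\bK_-(-x)=1$ give the exact identity $\cchi_{u_1u_4}\G[u_2,u_1,u_4,u_3]=-\chi$. By the passing rule, $\cchi_{u_1u_4}\G[u_1,u_4,u_2,u_3]=\chi$. On the other hand, $\G[u_1,u_4,u_2,u_3]$ is obtained from $\G[u_1,u_2,u_3,u_4]$ by the bounded matrices $\bRc(2x-\eta)$ and $\bRc(2x)$. So it is $Y\otimes\chi$ up to a negligible term, and $\cchi Y-1$ is negligible.
\end{proof}

\subsection{Characterisation of the ground state}

\begin{theorem}\label{th-gs}
Suppose that $h_+^z<0$ and $(-1)^Nh_-^z>0$. For $N$ large enough, $H_\xi$ has a unique ground state $\Omega$, with a gap at least $c>0$. Its energy is $E_N$, and its $\bT(x)$-eigenvalue is $1$ for $x\in S_\delta$, both up to negligible terms.
\end{theorem}

\begin{proof}
By \eqref{Tprop}, the $\bT(x)$ have a common orthonormal eigenbasis. Let $f$ be one of the eigenvalue functions. Then $f(0)=1$ and $f(-\bar x)=\overline{f(x)}$. By \eqref{inv}, $|f|-1$ is negligible on both edges of $S$, and $f$ has no zero within distance $\delta$ of them.

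Suppose that $f$ has no zero in $S$. Then $\log|f|$ is negligible on $S$ by the maximum principle, and on $S_\delta$ by \eqref{inv}. After decreasing $\delta$, it follows that $f-1$ is negligible on $S_\delta$. In particular the energy is $E_N$ up to a negligible term.

Suppose that $f$ has a zero $z\in S$. Then $\log|f(x)|\le-G(x,z)+C\varrho^N$, where $G$ is the Green function of the cylinder $S/\pi\Z$. As $z$ stays away from the edges, $G(-it,z)\ge ct$ for small $t>0$. Lemma~\ref{lem-fused} and Cauchy's inequality give $|f''|\le CN^2$ for $|x|\le1/N$. Taking $t=\varrho^{N/2}$, we find $if'(0)\ge c/2$ for large $N$. Since $-i[\eta]>0$, \eqref{Hder} shows that the energy exceeds $E_N$ by a positive constant.

It remains to see that exactly one eigenvector has no zero. Because $f(-\eta-x)=f(x)$, the number of zeros in $S/\pi\Z$ is $-2$ times the winding number of $f$ along $[0,\pi]$. The eigenvalue functions, with their multiplicities, depend continuously on the parameters. So the number of eigenvectors without zeros is constant along any path on which the error in \eqref{inv} is smaller than $1$ for real $x$.

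We send $\xi$ to $0$, join the Ising ray of the appendix at both boundaries, and let $\zeta\to\infty$ along it. On this ray, $J_z/J_x=O(e^\zeta)$, and the numerical matrices in the proof of \eqref{inv} are bounded for real $x$. By \eqref{sinbound}, the error is then uniformly small for $N\ge3$ and large $\zeta$. The rest of the path is compact. At the end, by \eqref{ising} and crossing symmetry, $\bT(x)$ tends to $e^{-2ix\mathcal{N}}$ for real $x$. Here $\mathcal{N}$ is diagonal in the spin basis, and counts the pairs of parallel neighbours and the end spins which are not favoured by their field. Under our sign condition, exactly one configuration has $\mathcal{N}=0$.
\end{proof}

\section{Correlation functions: main result}\label{sec-main}

We first choose a basis of local operators. Let $n=2m$, let $y$ be a row, and let $\eps\in\{+,-\}^n$ be a \emph{path}. We define heights $\nu_l=\sum_{l'>l}\eps_{l'}$, and
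\begin{equation}\label{z}
z_l=\begin{cases}a+\nu_l\eta+y_l&\text{if }\eps_l=-,\\ b+\nu_l\eta-y_l&\text{if }\eps_l=+,\end{cases}
\qquad \mathsf{c}_\eps(y)=X(z_1)^\perp\otimes\dots\otimes X(z_n)^\perp .
\end{equation}
By \eqref{wedge}, the exterior product of the two vectors available at position $l$ is $\pm[y_l-\alpha_2][\nu_l\eta-\alpha_1-\alpha_3]$. It does not vanish if $|\im y_l|<\varpi/2$. The $\mathsf{c}_\eps(y)$ then form a basis of the dual of $V^{\otimes n}$. For the row
\begin{equation}\label{y0}
y_1=\dots=y_m=-\eta,\qquad y_{m+1}=\dots=y_n=0,
\end{equation}
we obtain in this way a basis of the operators on the first $m$ sites:
\begin{equation}\label{O}
O_\eps=\bigotimes_{j=1}^m X(z_j)\,X(z_{n+1-j})^\perp ,
\end{equation}
in which the $j$-th factor is the rank one operator $u\mapsto(X(z_{n+1-j})\wedge u)\,X(z_j)$ on site $j$.

Suppose that $\eps$ has at least $m$ minus signs. The positions of the $m$ rightmost minus signs are called \emph{marked}, and the other positions $p_1<\dots<p_m$ are called \emph{roots}. To the $j$-th root we attach the function
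\begin{equation}\label{w}
w_j(v)=X(z_{p_j})\wedge X\big(a+(p_j-2j)\eta+2v-y_{p_j}\big)\,\prod_{l>p_j}[v-y_l]\prod_{l<p_j}[v-y_l-\eta].
\end{equation}
Note that $p_j-2j$ is the number of roots to the right of $p_j$ minus the number of marked positions there. Finally, we need theta functions with quasi-periods $\eta$ and $2\eta$:
\begin{equation}
\vartheta(u)=\theta_1'(0)\,\frac{\theta_1(u|\eta/\pi)}{\theta_1'(0|\eta/\pi)},\qquad \tilde\theta_j(u)=\theta_j(u|2\eta/\pi).
\end{equation}

\begin{theorem}\label{th-main}
Let $0<2\zeta<\varpi$, and let $h_+$ be any real field with $h^z_+<0$, parametrised by \eqref{h} and \eqref{alpha}. Let $N\to\infty$, with $h_-$ bounded and $(-1)^Nh_-^z$ bounded below by a positive constant. Then the mean value of every local operator in the ground state of \eqref{H} has a limit, which does not depend on $h_-$. If $\eps$ has at least $m$ minus signs, then
\begin{multline}\label{main}
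\lim_{N\to\infty}\langle O_\eps\rangle=\int_{C_1}\!\cdots\!\int_{C_m}\ \prod_{j=1}^m\Bigg\{\frac{\theta_1'(0)\,dv_j}{2\pi i}\,\frac{\tilde\theta_4(2v_j)}{\tilde\theta_4(0)}\,\frac{w_j(v_j)}{\vartheta(v_j)^{2m}}\prod_{i=1}^3\frac{[\alpha_i]}{[v_j-\alpha_i]}\Bigg\}\\
\times\prod_{1\le i<j\le m}\frac{\vartheta(v_i-v_j)\,\vartheta(v_i+v_j)}{[v_i-v_j+\eta]\,[v_i+v_j]} .
\end{multline}
Here $y$ is the row \eqref{y0}, $C_j=[0,\pi]-i\delta$ if $p_j\le m$, and $C_j=[0,\pi]+i\delta$ if $p_j>m$, with $\delta>0$ small.

If $\eps$ has at least $m$ plus signs, the limit is given by the right-hand side of \eqref{main} for the path $-\eps$ and the parameters $(-\alpha_1,\alpha_2,-\alpha_3)$.
\end{theorem}

\begin{rem}
The substitution in the last sentence leaves $h_+$ unchanged and sends each $z_l$ to $-z_l$, so that it preserves the operator \eqref{O}. The theorem therefore covers all $4^m$ elements of the basis. The paths with $\sum_l\eps_l\ne0$ correspond to operators which change the height. They are given by the same $m$-fold integral as the others. The case $h_+^z>0$ follows by reversing all spins.
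\end{rem}

\begin{rem}
For $m=1$ the theorem says that, for all $u\in V$,
\begin{equation}\label{m1}
\lim_{N\to\infty}\big\langle u\,X(a)^\perp\big\rangle=\int_{[0,\pi]-i\delta}\frac{\theta_1'(0)\,dv}{2\pi i}\,\frac{\tilde\theta_4(2v)}{\tilde\theta_4(0)}\,\frac{[v]\ u\wedge X(a+2v)}{\vartheta(v)^2}\prod_{i=1}^3\frac{[\alpha_i]}{[v-\alpha_i]},
\end{equation}
with a similar formula for $u\,X(b)^\perp$. These give the three components of the boundary magnetisation. As a check, take a longitudinal field and let $\varpi\to\infty$. To first order in $e^{-2\zeta}$, \eqref{m1} gives the probability $e^{-2\zeta}(1+e^{-2\beta_3})^2$ that the first spin is down. This agrees with the value $(J_z+|h^z_+|)^{-2}$ of perturbation theory. We have not compared \eqref{main} term by term with the formulas of \cite{Hara,NT25}.
\end{rem}

\section{Correlation functions: details of the proof}\label{sec-proof}

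We treat the paths with at least $m$ minus signs. The argument applies without change to the parameters $(-\alpha_1,\alpha_2,-\alpha_3)$, with the same function $k$. We fix small real $\xi_1,\dots,\xi_m$ with $\xi_i\ne\pm\xi_j$ for $i\neq j$, and remove them at the end.

\subsection{Functional equations}

Let $g_N(x)=\langle\Omega|\G(x)|\Omega\rangle\in V^{\otimes n}$, with $\Omega$ as in Theorem~\ref{th-gs}. Let $\mathcal{O}$ be the connected domain defined by $-\zeta+\delta<\im x_j<\delta$ and $x_i+x_j\notin\pi\Z$ for $i\ne j$. We introduce the row
\begin{equation}\label{ystar}
y^*=(\xi_1-\eta,\dots,\xi_m-\eta,\,\xi_m,\dots,\xi_1).
\end{equation}
It is obtained from $y(\xi)$ by left reflections and exchanges of the first $m$ entries. The corresponding matrix $\mathcal{S}$ acts on the first $m$ factors only. Let $\boldsymbol\chi$ be the product of the forms $\cchi$ on the pairs of factors $(j,n+1-j)$. If $O$ is an operator on the first $m$ sites, let $\check O$ be the same operator acting on $V^{\otimes n}$, site $j$ being identified with the factor $n+1-j$.

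\begin{prop}\label{prop-eq}
Every subsequence of $(g_N)$ has a further subsequence which converges locally uniformly on $\mathcal{O}$. The limit $g$ is $2\pi$-periodic in each variable and satisfies
\begin{equation}\label{qKZ}
g(s_jx)=M_j(x)\,g(x),\qquad 0\le j\le m.
\end{equation}
Along this subsequence, $\langle\Omega|O|\Omega\rangle\to\pm\boldsymbol\chi\,\check O\,\mathcal{S}\,g(\xi)$, with a sign independent of $O$.
\end{prop}

\begin{proof}
The vector $\G(x)$ is obtained from a product of $\bU$'s by exchanges with arguments $x_i-x_j$ and $x_i+x_j+\eta$. So $g_N$ is holomorphic on $\mathcal{O}$. By Lemma~\ref{lem-fused}, it is locally bounded, uniformly in $N$, where all the $x_j$ lie in $S$.

It satisfies \eqref{qKZ} exactly for $j\ge1$. By \eqref{Y} and Theorem~\ref{th-gs}, it satisfies \eqref{qKZ} for $j=0$ up to a negligible term, outside the hyperplanes of Lemma~\ref{lem-Y}. These relations allow us to reflect, one after the other, the variables with positive imaginary part. Hence $g_N$ is locally bounded on $\mathcal{O}$ outside the hyperplanes, and then on all of $\mathcal{O}$ by the maximum principle. Montel's theorem gives the first two assertions.

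We have $\bR(0)=P$, and for $i<j$ the factors with arguments $\xi_j-\xi_i$ and $\xi_i-\xi_j$ cancel by unitarity. So $\bP_{m+1}(\xi_m)\cdots\bP_n(\xi_1)$ is an operator on the chain alone, multiplied on the right by the permutations of the sites $j\le m$ with the factors $n+1-j$. It follows that $\check O\,\G(\xi)=\G(\xi)\,O$.

Let $\mathsf{t}$ be the form which brings $y(\xi)$ to the order $(-\eta-\xi_1,\xi_1,-\eta-\xi_2,\xi_2,\dots)$ and then contracts each pair as in \eqref{UT}. Then $\mathsf{t}\,\G(\xi)=\prod_j\bT(\xi_j)$. By Theorem~\ref{th-gs}, $\langle\Omega|O|\Omega\rangle-\mathsf{t}\,\check O\,g_N(\xi)$ is negligible.

It remains to show that $\mathsf{t}=\pm\boldsymbol\chi\mathcal{S}$, since $\mathcal{S}$ commutes with $\check O$. The contraction of the first pair is the left reflection, which turns this pair into $(\xi_1-\eta,\xi_1)$, followed by $\cchi$. By the passing rule, the form $\cchi$ may be postponed until the first entry of the next pair has been moved across, reflected and moved back. Continuing in this way, we find that $\mathsf{t}$ is $\pm\cchi^{\otimes m}$ composed with the matrix which leads to the row $(\xi_1-\eta,\xi_1,\xi_2-\eta,\xi_2,\dots)$. Moving each $\xi_j$ across the later pairs turns this row into $y^*$, and $\cchi^{\otimes m}$ into $\pm\boldsymbol\chi$.
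\end{proof}

\subsection{An integral solution}

Let $\Gamma$ be the elliptic gamma function with periods $\pi\omega$ and $2\eta$,
\[
\Gamma(u)=\prod_{r,s\ge0}\frac{1-e^{2i(-u+(r+1)\pi\omega+2(s+1)\eta)}}{1-e^{2i(u+r\pi\omega+2s\eta)}},
\]
and let $d(u)=\Gamma(u)\Gamma(\eta-u)$. Modulo $\pi$, the poles of $d$ are at $-2s\eta-r\pi\omega$ and $(2s+1)\eta+r\pi\omega$, with $r,s\ge0$. The difference and reflection equations of $\Gamma$ give
\begin{equation}\label{d}
d(\eta-u)=d(u),\qquad \frac{d(u+2\eta)}{d(u)}=-e^{2iu+i\eta}\frac{[u]}{[u+\eta]},\qquad d(u)\,d(u+\eta)=\frac{\mathrm{const}}{[u]\,\vartheta(u)}.
\end{equation}
Put $D(v,y)=d(v-y)\,d(v+y)$. For a path with at least $m$ minus signs and a general row $y$, we define
\begin{multline}\label{I}
I_\eps(y)=\int_{C_1}\!\cdots\!\int_{C_m}\ \prod_{j=1}^m\Bigg\{dv_j\,\frac{\tilde\theta_1(2v_j-\eta)\,w_j(v_j)}{\prod_i[v_j-\alpha_i]}\prod_{l=1}^n[v_j+y_l]\,D(v_j,y_l)\Bigg\}\\
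\times\prod_{i<j}\frac{\vartheta(v_i-v_j)\,\vartheta(v_i+v_j-\eta)}{[v_i-v_j+\eta]\,[v_i+v_j]}.
\end{multline}
The integrand is $\pi$-periodic in each $v_j$. In the last product, the zeros of the denominator at $v_i-v_j=-\eta$ and $v_i+v_j=0$ are cancelled by the numerator. The factors $[v_j+y_l]$, $[v_j-y_l]$ and $[v_j-y_l-\eta]$ cancel the corresponding poles of $D$. It follows that $I_\eps$ is holomorphic in the domain
\[
\mathcal{D}:\qquad -\zeta-\delta<\im y_l<-\delta\quad(l\le m),\qquad -\zeta+\delta<\im y_l<\delta\quad(l>m).
\]
If all the $y_l$ are in the interior of $S$, all the contours can be moved to $[0,\pi]$.

Let $\B(y)$ be the span of the $\mathsf{c}_\eps(y)$ with at least $m$ minus signs. Let $I(y)$ be the linear form on $\B(y)$ with $I(y)(\mathsf{c}_\eps)=I_\eps(y)$. To the left of the last marked position, the covectors in \eqref{z} run over a basis, and \eqref{I} is linear in each of them. So $I(y)$ is still given by \eqref{I} when these covectors are arbitrary.

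\begin{prop}\label{prop-I}
Let a move take $y$ to $\tilde y$, and let $M$ be the matrix
\begin{equation}\label{Malg}
\frac{\check R_{l,l+1}(y_l-y_{l+1})}{[y_l-y_{l+1}+\eta]},\qquad \frac{K(y_n)_n}{A(-y_n)}\qquad\text{or}\qquad e^{4im(y_1+\eta)}\,\frac{K(y_1+\eta)_1}{A(-y_1-\eta)},
\end{equation}
according to its kind. If $y,\tilde y\in\mathcal{D}$ and $\mathsf{c}\in\B(\tilde y)$, then $\mathsf{c}M\in\B(y)$ and $I(\tilde y)(\mathsf{c})=I(y)(\mathsf{c}M)$.
\end{prop}

\begin{proof}[Proof for the exchanges]
By analytic continuation we may take generic $y_l$ in the interior of $S$, and real contours. The integrand is then the product of a function symmetric in the $v_j$ and in the $y_l$ with
\begin{equation}\label{weight}
\prod_jw_j(v_j)\prod_{i<j}\frac{[v_i-v_j-\eta]}{[v_i-v_j]}.
\end{equation}
It is enough to compare the symmetrisations of \eqref{weight} in the $v_j$. Roots at other positions see the two exchanged entries symmetrically. We may therefore keep only these two positions. We call their entries $(y,y')$, and absorb in $a$ and $b$ the height on their right. By \eqref{pair}, the forms
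\[
\gamma_\lambda(y,y')=X(\lambda-\eta+y)^\perp\otimes X(\lambda+y')^\perp\qquad\text{satisfy}\qquad \gamma_\lambda(y',y)\,M=\gamma_\lambda(y,y').
\]

\emph{Two marked positions.} The form is $\gamma_a$, and there is nothing more to prove.

\emph{Two roots.} The form is either $\gamma_{-b}$ or arbitrary. The $\gamma_\lambda$ span the dual of $V\otimes V$, so it is enough to treat $\gamma_\lambda$ for generic $\lambda$. Put $e=(a-\lambda)/2$. By \eqref{wedge}, and up to the factor $\prod_{j=1,2}[v_j+\frac{a+\lambda}2]$, the symmetrised weight is
\[
F(y,y')=[v_1-y+e+\eta][v_2-y'+e][v_1-y'][v_2-y-\eta]\frac{[v_1-v_2-\eta]}{[v_1-v_2]}+(v_1\leftrightarrow v_2).
\]
In each $v_j$, this is a theta function of order two whose zeros have sum $y+y'-e$. Both $F(y,y')$ and $F(y',y)$ vanish at $(v_1,v_2)=(y',y'+\eta)$. Both are equal to $[e][e+\eta][y-y'-\eta][y'-y-\eta]$ at $(v_1,v_2)=(y',y)$. So their difference vanishes identically for $v_1=y'$, and likewise for $v_1=y$. Hence it is zero.

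\emph{One root and one marked position.} The forms which occur are of the two following types, given with their weights:
\begin{align*}
u^\perp\otimes X(a+y')^\perp&\ \longmapsto\ [v-y']\ u\wedge X(a-\eta+2v-y),\\
X(a+\eta+y)^\perp\otimes u^\perp&\ \longmapsto\ [v-y-\eta]\ u\wedge X(a+2v-y').
\end{align*}
On the intersection of the two types, both rules give $[v-y'][v-y-\eta][v+a]$. So they define a linear map on the three-dimensional annihilator of $X(a+\eta+y)\otimes X(a+y')$. This annihilator contains $\gamma_\lambda(y,y')$ for $\lambda=a$, $a+2\eta$ and $-a-2y'$. The three weights are
\[
[v-y][v-y'][v+a-\eta],\quad [v-y-\eta][v-y'-\eta][v+a+\eta],\quad [v-y'][v-y'-\eta][v+a+y'-y].
\]
They are linearly independent, as one sees at $v=y'$ and $v=y'+\eta$. For the exchanged row and the same three values of $\lambda$, the rules give the same weights for $\gamma_\lambda(y',y)$. So $M$ preserves the annihilator and the weights.

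If the marked position is the last one, the whole annihilator occurs, with arbitrary covectors on its left, and we are done. Otherwise only the paths $(+,-)$ and $(-,+)$ occur. They span the forms which also annihilate $X(b-\eta-y)\otimes X(b-y')$, and this subspace is preserved by \eqref{pair}.
\end{proof}

\begin{proof}[Proof for the reflections]
We shall use that
\begin{equation}\label{key}
A(-t)\,[v-t]\,X(a+2v+t)-[v+t]\,K(t)\,X(a+2v-t)=C(t)\prod_{i=1}^3[v-\alpha_i],
\end{equation}
with a vector $C(t)$ independent of $v$. Indeed, both sides are theta functions of $v$ with the same multipliers. The left-hand side vanishes at $v=\alpha_1$, by \eqref{KX} for the parameters $(\alpha_1,-\alpha_2,-\alpha_3)$. It vanishes at $\alpha_2$ and $\alpha_3$ by symmetry.

An entry $y$ to the right, or to the left, of a root with variable $v$ contributes to \eqref{I} the factor
\[
D^+(v,y)=[v-y][v+y]D(v,y),\qquad\text{or}\qquad D^-(v,y)=[v-y-\eta][v+y]D(v,y).
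\]
By \eqref{d},
\begin{equation}\label{Dpm}
\begin{aligned}
&D^+(v,-y)=D^+(v,y),&&D^+(-\eta-v,y)=e^{4iv+2i\eta}D^+(v,y),\\
&D^-(\eta-v,y)=D^-(v,y),&&D^-(v,-2\eta-y)=e^{4i(y+\eta)}D^-(v,y).
\end{aligned}
\end{equation}
Also, \eqref{KX} gives $X(a-t)^\perp K(t)=A(-t)X(a+t)^\perp$, and shows that $X(b+t)^\perp K(t)$ is a multiple of $X(b-t)^\perp$.

\emph{Right reflection.} Put $t=y_n$. The last two relations show that $\B$ is preserved. If the position $n$ is marked, the claim follows from \eqref{Dpm}.

If it is a root, with variable $v=v_m$, the difference of the two sides contains the left-hand side of \eqref{key}, paired with $X(b+t)^\perp$. The product $\prod_i[v-\alpha_i]$ therefore cancels, and the dependence on $v$ reduces to
\[
\tilde\theta_1(2v-\eta)\,D(v,y_n)\prod_{l<n}D^-(v,y_l)\prod_{i<m}\frac{\vartheta(v_i-v)\,\vartheta(v_i+v-\eta)}{[v_i-v+\eta][v_i+v]}.
\]
This function has no pole for $\delta\le\im v\le\zeta/2$, and it is odd under $v\mapsto\eta-v$. Its integral is zero.

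\emph{Left reflection.} Put $t=y_1+\eta$. If the position $1$ is marked, then $\nu_1=1$, its covector is $X(a+t)^\perp$, and the claim follows from \eqref{Dpm}.

If it is a root, with variable $v=v_1$, its covector is arbitrary, so that $\B$ is preserved. This covector is paired with $X(a+2v-t)$, and the entry $y_1$ contributes $D^-(v,y_1)/[v-t]$ for this root. By \eqref{Dpm}, the difference of the two sides again contains the left-hand side of \eqref{key}. The dependence on $v$ reduces to
\[
\frac{\tilde\theta_1(2v-\eta)}{[v-y_1][v+y_1+\eta]}\prod_{l=1}^nD^+(v,y_l)\prod_{j>1}\frac{\vartheta(v-v_j)\,\vartheta(v+v_j-\eta)}{[v-v_j+\eta][v+v_j]}.
\]
This function has no pole for $-\zeta/2\le\im v\le-\delta$. Under $v\mapsto-\eta-v$, the denominators are invariant, and each of the $2m$ factors $D^+$ is multiplied by $e^{4iv+2i\eta}$. Each of the $m-1$ products $\vartheta\vartheta$ is multiplied by $e^{-8iv-4i\eta}$, and $\tilde\theta_1(2v-\eta)$ by $-e^{-8iv-4i\eta}$. So the function is odd, and its integral is zero.
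\end{proof}

The matrices \eqref{Malg} differ from \eqref{moves} by scalar factors. For nested rows, these are removed by the function
\begin{equation}\label{Z}
Z(x)=\prod_{j=1}^m\frac{e^{2ix_j}[2x_j]}{k(x_j)\,\tilde\theta_1(2x_j)}\prod_{i<j}\varphi(x_j-x_i)\,\varphi(-\eta-x_i-x_j),\qquad \varphi(u)=\frac{[u][u+\eta]}{\kappa(u)\,\vartheta(u)}.
\end{equation}
It is holomorphic and has no zeros for $-\zeta+\delta<\im x_j<\delta$. We have $\varphi(-\eta-u)=e^{2iu+i\eta}\varphi(u)$. Using \eqref{kappa} and \eqref{k}, we find that $Z(s_jx)/Z(x)$ is
\[
e^{-4imx_1}\frac{k(x_1)}{k(-x_1)},\qquad \frac{\kappa(x_{j+1}-x_j)^2}{[x_{j+1}-x_j+\eta]^2},\qquad -\frac{\kappa(2x_m)}{[2x_m]}
\]
for $j=0$, $0<j<m$ and $j=m$ respectively. These are the ratios between the products of the matrices \eqref{Malg} and the $M_j$.

Let $\Pi(x)$ be the projector of $V^{\otimes n}$ which, in the basis dual to the $\mathsf{c}_\eps(y(x))$, keeps the paths with at least $m$ minus signs. Let $\mathbf{I}(x)$ be the vector in its range which induces the form $I(y(x))/Z(x)$ on $\B(y(x))$. Propositions~\ref{prop-eq} and \ref{prop-I} show that $F=\mathbf{I}$ and $F=\Pi g$ both satisfy
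\begin{equation}\label{sys}
F(s_jx)=\Pi(s_jx)\,M_j(x)\,F(x),\qquad 0\le j\le m.
\end{equation}

\subsection{Uniqueness}

Let $\epsilon>0$ be so small that $2m\epsilon<1$ and $(1+\epsilon)\zeta<\varpi/2$. Let $c=-\epsilon\zeta\,(1,2,\dots,m)$. For $t\in\mathbb{R}^m$ we have $s_j(t+ic)=r_jt+ic^{(j)}$, where $r_j$ is a signed permutation.

By a \emph{solution} we mean a $2\pi$-periodic function which satisfies \eqref{sys} for $\im x=c$, and is holomorphic near the tubes over the $m+1$ segments $[c,c^{(j)}]$. The functions $\mathbf{I}$ and $\Pi g$ are solutions. Indeed, for small $\delta$ the tubes with $j\ge1$ lie in $\mathcal{O}$. So does the half $\im x_1\le0$ of the tube with $j=0$, and \eqref{sys} extends the functions to the other half.

The parameters $(\zeta,\varpi,\beta_1,\beta_2,\beta_3)$ range over a convex set. We join the given ones by a segment to a distant point of the Ising ray, and choose one $\epsilon$ for the whole segment and the ray.

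\begin{lemma}\label{lem-unique}
Except at finitely many points of this segment, the space of solutions has dimension at most one.
\end{lemma}

\begin{proof}
Write $F(t+ic)=\sum_{q\in\Z^m}F_qe^{iq\cdot t}$. Let $\mathcal{M}_j$ be the operator of multiplication by $\Pi(s_jx)M_j(x)$ on the torus $\im x=c$. By holomorphy along the $j$-th segment, \eqref{sys} reads
\begin{equation}\label{fourier}
F_q=e^{q\cdot(c^{(j)}-c)}\,(\mathcal{M}_jF)_{r_jq}.
\end{equation}
The vectors $c^{(j)}-c$ are $\zeta$ times fixed positive multiples of $e_1$, $e_2-e_1$, \dots, $e_m-e_{m-1}$, $-e_m$. Their non-negative combinations fill $\mathbb{R}^m$. So for each $q\ne0$ we can choose $j(q)$, independently of the parameters, such that $q\cdot(c^{(j(q))}-c)\le-c_0\zeta|q|$, with $c_0>0$.

We keep the equation \eqref{fourier} with $j=j(q)$ for each $q\ne0$, and all $m+1$ equations for $q=0$. We write this system as $LF=0$, with
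\[
L:\ \ell^2(\Z^m,V^{\otimes n})\longrightarrow\ell^2(\Z^m\setminus\{0\},V^{\otimes n})\oplus(V^{\otimes n})^{m+1}.
\]
Because of the exponential weights, $L$ is a compact perturbation of the map $F\mapsto((F_q)_{q\ne0},0)$. So it is a Fredholm operator, and it depends analytically on the parameters.

Along the Ising ray the weights tend to zero. The arguments of $\bRc$ and $\bK$ in \eqref{M} have imaginary parts in a fixed compact subinterval of $(-\zeta,0)$, in units of $\zeta$. By the appendix, $\Pi$ and the $M_j$ therefore tend uniformly to constant projectors $\Pi^\infty$ and $M_j^\infty$, which are diagonal in the spin basis. For $j\ge1$, $M_j^\infty$ requires that the spins it acts on be antiparallel in pairs. The projector $M_0^\infty$ fixes the first and the last spin.

Thus $L$ converges in norm to a Fredholm operator whose kernel is given by $F_q=0$ for $q\ne0$, and $F_0=\Pi^\infty M_j^\infty F_0$ for all $j$. These conditions leave one alternating configuration. Hence $\dim\ker L\le1$ at distant points of the ray. The kernel of an analytic family of Fredholm operators has its minimal dimension outside a discrete set \cite[Chapter XI]{GGK}. This proves the lemma.
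\end{proof}

\subsection{Proof of Theorem~\ref{th-main}}

At the row $y^*$ of \eqref{ystar}, the last relation in \eqref{d} eliminates the gamma functions. We also use $\vartheta(u-\eta)=-e^{2iu-i\eta}\vartheta(u)$, and the fact that $\tilde\theta_1(2v-\eta)$ is a multiple of $e^{2iv}\tilde\theta_4(2v)$. We find that $I_\eps(y^*)$ is a non-zero multiple, independent of $\eps$, of an integral $J(\mathsf{c}_\eps)$. This integral is the right-hand side of \eqref{main}, with $w_j$ taken for the row $y^*$ and with the replacement
\begin{equation}\label{repl}
\frac1{\vartheta(v_j)^{2m}}\ \longrightarrow\ \prod_{l=1}^m\frac{[v_j+\xi_l]}{[v_j-\xi_l]\,\vartheta(v_j-\xi_l)\,\vartheta(v_j+\xi_l)}.
\end{equation}
We extend $J$ linearly to $\B(y^*)$.

\begin{lemma}\label{lem-trace}
The form $\boldsymbol\chi$ belongs to $\B(y^*)$, and
\begin{equation}\label{trace}
J(\boldsymbol\chi)=\prod_{j=1}^m\Bigg\{\frac{\tilde\theta_4(2\xi_j)\,[2\xi_j]}{\tilde\theta_4(0)\,\vartheta(2\xi_j)}\prod_{i=1}^3\frac{[\alpha_i]}{[\xi_j-\alpha_i]}\Bigg\}\prod_{l<j}\frac{[\xi_j-\xi_l][\xi_j+\xi_l]}{\vartheta(\xi_j-\xi_l)\,\vartheta(\xi_j+\xi_l)}.
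\end{equation}
\end{lemma}

\begin{proof}
Consider the pair $(\xi_j-\eta,\xi_j)$, with height $\nu$ on its right. Put $X_-=X(a+\nu\eta+\xi_j)$ and $X_+=X(b+\nu\eta-\xi_j)$. Then
\[
\cchi=\frac{X_+^\perp\otimes X_-^\perp-X_-^\perp\otimes X_+^\perp}{X_+\wedge X_-}.
\]
The two terms are those of \eqref{z} for the signs $(+,-)$ and $(-,+)$. Expanding from the outermost pair inwards, we write $\boldsymbol\chi$ as a combination of paths with exactly $m$ minus signs.

The two terms of the innermost pair have the same integrand. Their root $v$ is integrated along $\im v=-\delta$ and $\im v=\delta$ respectively. Between these lines the only pole is at $v=\xi_m$, so that the difference is a residue. At $v=\xi_m$, the exterior product in \eqref{w} is $X_+\wedge X_-$. For any other root $v_i$, the factors in \eqref{w} and \eqref{repl} which involve $\xi_m$ cancel the two-body factor of $v_i$ and $v$ exactly. What remains is the integrand for $m-1$ sites, times the factors of \eqref{trace} with $j=m$. We conclude by induction.
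\end{proof}

In particular $\mathbf{I}\ne0$. Suppose first that the parameters are not exceptional in Lemma~\ref{lem-unique}. Then, for every limit $g$ in Proposition~\ref{prop-eq}, $\Pi g$ is a constant multiple of $\mathbf{I}$ on $\mathcal{O}$. By Proposition~\ref{prop-I}, the form $\mathsf{c}\mapsto\mathsf{c}\,\mathcal{S}g(\xi)$ on $\B(y^*)$ is then a multiple of $J$.

Let $O_\eps(\xi)$ be the operator \eqref{O} for the row $y^*$. We have $\boldsymbol\chi\check O_\eps(\xi)=(-1)^m\mathsf{c}_\eps(y^*)$. Applying Proposition~\ref{prop-eq} to this operator and to the identity, we obtain
\begin{equation}\label{inhom}
\lim_{N\to\infty}\langle\Omega|O_\eps(\xi)|\Omega\rangle=(-1)^m\,\frac{J(\mathsf{c}_\eps)}{J(\boldsymbol\chi)}.
\end{equation}
The right-hand side does not depend on the subsequence, so the whole sequence converges.

We now let $\xi\to0$. The norm of $H_\xi-H$ tends to zero uniformly in $N$, and the gap is bounded below by Theorem~\ref{th-gs}. So the ground state projectors converge in norm, uniformly in $N$. Since $J(\boldsymbol\chi)\to(-1)^m$, \eqref{inhom} gives \eqref{main}.

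It remains to treat exceptional parameters. We use the following consequence of quasi-adiabatic continuation \cite{BMNS}. Consider a $C^1$ family of nearest neighbour Hamiltonians, whose local terms and their derivatives are uniformly bounded. Suppose that their ground states are unique, with a gap bounded below uniformly in $N$ and in the parameter. Then the mean value of a fixed local operator is a Lipschitz function of the parameter, uniformly in $N$.

By Theorem~\ref{th-gs}, this applies along the segment of Lemma~\ref{lem-unique}, with $h_-$ kept fixed. The operators $O_\eps$ and the right-hand side of \eqref{main} are continuous in the parameters. Hence \eqref{main} extends to the finitely many exceptional points. \qed

\section{Conclusion}

We have proved that the ground state of the antiferromagnetic open XYZ chain has a local limit at its boundary, and we have written all its correlation functions as the integrals \eqref{main}. The three boundary parameters are free. They enter the integration measure only through the factors $[\alpha_i]/[v_j-\alpha_i]$, and the operators which change the height require no additional integration.

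Some cases are not covered. If $h_+^zh_-^z=0$, the boundaries do not both select a N\'eel order. If they select opposite orders, every eigenvalue of the transfer matrix has zeros in the strip $S$, and section~\ref{sec-proof} would have to be adapted. For $J_xJ_yJ_z<0$, the matrix $W$ in Lemma~\ref{lem-fused} is no longer positive, and $\bR$ has further poles in the region that we use. We make no claim about these cases.

\appendix
\section{Normalisation functions and the Ising limit}

For $0<\im\alpha<\varpi$, let
\begin{equation}\label{kalpha}
k_\alpha(u)=\exp\sum_{q\ge1}\frac{\cos q(2\alpha-\pi\omega)}{q\sinh q\varpi}\Big(1-\frac{\cos q(2u+\eta)}{\cosh q\zeta}\Big).
\end{equation}
The series converges for $|\im u+\zeta/2|<\zeta/2+\min(\im\alpha,\varpi-\im\alpha)$. We have $k_\alpha(-\eta-u)=k_\alpha(u)$, and the product formula for $\theta_1$ gives $k_\alpha(u)k_\alpha(-u)=[\alpha+u][\alpha-u]/[\alpha]^2$. So $\kappa=[\eta]\,k_\eta$ satisfies \eqref{kappa}.

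For real $t$, the function $e^{2it}[2t+\eta]/\kappa(-2t)$ has modulus one and winding number zero. Its logarithm is odd, and holomorphic for $|\im t|<\zeta/2$. We write it as $-2\sum_qb_q\cosh(q\zeta)\sin2qt$, and set
\begin{equation}
k(x)=\exp\Big(ix+\sum_{q\ge1}b_q\sin2qx\Big)\prod_{i=1}^3k_{\alpha_i}(x).
\end{equation}
The new series converges for $|\im x|<\zeta$. The last relation in \eqref{k} holds on the line $x=t-\eta/2$ by construction. It continues $k$, without zeros, to a neighbourhood of $S$. The other relations in \eqref{k} are immediate, and $\overline{k(x)}=k(-\bar x)$. Both $\kappa$ and $k$ are analytic in the parameters.

The \emph{Ising ray} is the set of parameters
\begin{equation}
\varpi=(4m+8)\zeta,\qquad (\alpha_1,\alpha_2,\alpha_3)=\Big(\frac{\pi\omega}2,\ \frac{\pi+\pi\omega}2,\ \frac\pi2+i\zeta\Big),\qquad \zeta\to\infty .
\end{equation}
On it the field is longitudinal. The series above, and \eqref{k} for the lower half of $S$, show that $\kappa(u)/[\eta]$ and $e^{-iu}k(u)$ tend to $1$ uniformly on $S$. The theta functions in $R$ and $K$ may be replaced by their trigonometric limits. Let $Q$ be the projector on parallel pairs of spins. For fixed $\epsilon>0$, uniformly for $-(1-\epsilon)\zeta\le\im u\le0$ and $x\in S$, we obtain
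\begin{equation}\label{ising}
\begin{aligned}
&\bRc(u)=1-Q+e^{-iu}Q+o(1),\\
&\bK(x)=\operatorname{diag}(1,e^{-2ix})+o(1),\qquad \widehat\bK(-x)=\operatorname{diag}(e^{-2ix},1)+o(1).
\end{aligned}
\end{equation}
When the imaginary part of the argument is at most $-\epsilon\zeta$, these matrices tend to diagonal projectors.

Finally, the ratio of the two components of $X(u)$ is $O(e^{-\varpi/2+|\im u|})$ for $|\im u|<\varpi/2$, and $X(u-\pi\omega)$ is proportional to $\sigma^xX(u)$. On the ray, $a=-\pi\omega-\pi-i\zeta$ and $b=-i\zeta$. So, for $|\im y_l|\le2\zeta$, the directions of $X(a+\nu_l\eta+y_l)$ and $X(b+\nu_l\eta-y_l)$ tend uniformly to those of $e_1$ and $e_2$. Hence $\Pi$ tends to the projector on the configurations with at least $m$ down spins. For the parameters $(-\alpha_1,\alpha_2,-\alpha_3)$, up and down spins are exchanged in this statement.

\end{document}
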